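\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cin}{\chi_{\mathrm{in}}}
\newcommand{\cout}{\chi_{\mathrm{out}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}
\title[Stability of boundary and lens rigidity]{Stability of local boundary rigidity and lens rigidity in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

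\begin{abstract}
Travel time tomography asks for a Riemannian metric, given the lengths and exit data of its geodesics. For smooth surfaces with partial data or with conjugate points, uniqueness is very recent. We prove stability. Near a strictly convex boundary point, the distances between nearby boundary points determine the metric with a logarithmic modulus of continuity, which is optimal up to the exponent. On a non-trapping surface with strictly convex boundary, the lens data determine the metric with an iterated logarithmic modulus.\\
Both estimates are uniform on arbitrarily large $C^k$-balls. The main tool is a construction of fibrewise holomorphic first integrals with prescribed behaviour along one fibre. It yields a Carleman-type formula in a layer of uniform depth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a compact Riemannian surface with strictly convex boundary. Suppose that it is \emph{non-trapping}, so that every geodesic leaves $M$ in finite time. A geodesic that enters at $a\in\partial M$, at an angle $\omega\in[0,\pi]$ with the boundary, leaves at some point $a'$ and angle $\omega'$ after a time $T$. The map
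\begin{equation}
L_g(a,\omega)=(a',\omega',T)
\end{equation}
is called the \emph{lens data} of $g$. It does not change when $g$ is pulled back by a diffeomorphism that fixes $\partial M$, and the \emph{lens rigidity problem} asks whether this is the only ambiguity. The \emph{local boundary rigidity problem} asks for $g$ near one boundary point, given only the distances between boundary points close to it. For $g=c^{-2}|\dd x|^2$ these are the problems of finding a sound speed $c$ from travel times.

Measurements are never exact, so one also needs to know how close two metrics are when their data are $\delta$-close. In dimension $\ge3$ the method of Uhlmann and Vasy \cite{UV} makes the local problem elliptic, and it gives H\"older estimates for sound speeds \cite{SUV16}. In dimension two this mechanism is absent: short geodesics see only a narrow cone of singularities, and along long geodesics the singularities at conjugate points can cancel \cite{MSU}. In this article we prove stability estimates for both two-dimensional problems, for general metrics and with no restriction on conjugate points. They are stated in Theorems \ref{local} and \ref{global}.

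\subsection{Notation and Background}
Let $g$ be a metric on $U\subset\R^2\cong\mathbb C$. We denote by $\pi:SU\to U$ the unit circle bundle, by $\varphi_t$ the geodesic flow, by $X$ its generator and by $\alpha$ the contact form. The Gram--Schmidt frame identifies $SU$ with $U\times S^1$. We call the fibre angle $\vartheta$ and measure all norms in these coordinates. A \emph{first integral} is a solution of $Xu=0$.

A function on $SU$ splits into fibrewise Fourier modes, $u=\sum_n u_n$, and we put $u_-=\sum_{n<0}u_n$. We call $u$ \emph{holomorphic} if $u_-=0$, and \emph{even} or \emph{odd} according to its behaviour under $v\mapsto -v$. Holomorphic functions form an algebra that is closed under uniform limits. If $X_\perp$ is the horizontal lift of the vector $v$ rotated by $\pi/2$, then
\begin{equation}\label{eta}
X=\eta_++\eta_-,\qquad X_\perp=i(\eta_+-\eta_-),
\end{equation}
where $\eta_\pm$ shifts modes by $\pm1$ \cite{GK,PSU}. Every non-trapping surface with strictly convex boundary is a disc and carries a strictly convex function \cite{BGL,PSU}.

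We now recall earlier work. For \emph{simple} surfaces, which in addition have no conjugate points, Mukhometov \cite{Mu} proved uniqueness and stability for sound speeds, and Pestov and Uhlmann \cite{PU05} proved uniqueness for general metrics. H\"older stability near generic simple metrics is due to Stefanov and Uhlmann \cite{SU}. In dimension $\ge3$, Stefanov, Uhlmann and Vasy \cite{SUV16,SUV21} solved the local problem, and the global one under a convexity assumption.

On surfaces the local problem remained open for much longer, and its linear version is false for general smooth weights \cite{Bo}. The recent preprint \cite{TT} proves injectivity for the linearised problem, both locally and on non-trapping surfaces, and \cite{LL} treats local and global lens rigidity of surfaces. We claim no priority for uniqueness. We use neither preprint and have not seen their full texts, so some overlap in technique is possible. To our knowledge, no explicit modulus of continuity was known for either non-linear problem.

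\subsection{Main results}
For the local problem we use boundary normal coordinates. Let $Q=[-1,1]_t\times[0,1]_s$, and let $\G(k,A)$ be the set of smooth metrics $g=\dd s^2+G(t,s)^2\dd t^2$ on $Q$ with
\[
\|G\|_{C^k}\le A,\qquad G\ge A^{-1},\qquad -\partial_sG(t,0)\ge A^{-1}.
\]
The last condition says that $\{s=0\}$ is strictly convex. After a constant rescaling, every strictly convex boundary point of a surface has such a chart. We write $d_g(t,t')$ for the distance in $Q$ between $(t,0)$ and $(t',0)$.

\begin{theorem}\label{local}
For every $\mu>0$ there is an integer $k$, and for every $A\ge2$ there are $h,C>0$, with the following property. If $g_1,g_2\in\G(k,A)$ and $|d_{g_1}-d_{g_2}|\le\delta\le\frac12$ on $[-A^{-1},A^{-1}]^2$, then
\begin{equation}
|G_1-G_2|\le C\,|\log\delta|^{-\mu}\quad\text{on }[-h,h]\times[0,h].
\end{equation}
\end{theorem}

The logarithm cannot be avoided. By Theorem \ref{sharp}, the estimate is false for $\mu>7k$, whatever the value of $h$.

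For the global problem let $M$ be the closed unit disc. Put $\ell_1(\delta)=\log(1/\delta)$ and $\ell_{j+1}=\log\ell_j$.

\begin{theorem}\label{global}
For every $\mu>0$ there is an integer $k$, and for every $A\ge2$ there are $N,C,\delta_0>0$, with the following property. Let $g_1,g_2$ be smooth non-trapping metrics on $M$ with $\|g_i\|_{C^k},\|g_i^{-1}\|_{C^0}\le A$, for which $\partial M$ has geodesic curvature $\ge A^{-1}$. Let $\rho\in C^\infty(M)$ satisfy $\|\rho\|_{C^k}\le A$ and $\Hess_{g_1}\rho\ge A^{-1}g_1$. If $\|L_{g_1}-L_{g_2}\|_{C^0}\le\delta\le\delta_0$, then there is a diffeomorphism $\psi$ of $M$ that fixes $\partial M$, with $\|\psi\|_{C^2}\le C$ and
\begin{equation}
\|\psi^*g_2-g_1\|_{C^0(M)}\le C\,\ell_N(\delta)^{-\mu}.
\end{equation}
\end{theorem}

Any two non-trapping metrics with strictly convex boundary obey these a priori bounds for some $A$. Neither theorem assumes that $g_1$ and $g_2$ are close. The integer $N$ counts the layers in a layer stripping argument, and we do not determine its least possible value. For sound speeds the gauge disappears.

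\begin{corollary}
If $g_i=c_i^{-2}|\dd x|^2$ in Theorem \ref{global}, then $\|c_1-c_2\|_{C^0}\le C\ell_N(\delta)^{-\mu/2}$.
\end{corollary}

\begin{proof}
Let $\epsilon=\ell_N(\delta)^{-\mu}$. The map $\psi$ preserves orientation and is conformal up to $O(\epsilon)$, so $\bar\partial\psi=O(\epsilon)$. The Cauchy--Pompeiu formula gives $\psi-\mathrm{id}=O(\epsilon)$, and interpolation gives $\dd\psi-\mathrm{id}=O(\epsilon^{1/2})$.
\end{proof}

\subsection{Key ideas and structure}
Equal data give a conjugacy $\kappa$ between the two geodesic flows, and the metrics are isometric if $\kappa$ maps fibres to fibres. Let $\sigma$ be a holomorphic first integral of $g_2$ that vanishes on one fibre. Then $W=\sigma\circ\kappa$ is a first integral of $g_1$ which is holomorphic over the boundary. As in \cite{PU05}, this replaces the non-linear problem by a linear one, namely to show that $W$ is also holomorphic over interior points.

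We do this with the elementary identity
\begin{equation}\label{flux}
\int_{S_aM}F\,\langle v,\nu\rangle\,\dd\vartheta=0,\qquad \nu\in T_aM,
\end{equation}
valid whenever $F$ has only modes $\ge2$. We apply it to $W$ times a kernel that has a pole along the geodesics through an interior point. The kernel carries a factor $e^{\lambda\Psi}$ that damps the geodesics on which nothing is known. This is Carleman's idea of a quenching function \cite{Ai}. Complex-analytic methods were used for attenuated transforms in the Euclidean plane in \cite{BS}. The difficulty is that $\Psi$ must be an exact holomorphic first integral of a metric that is not analytic.

In Section \ref{s2} we construct such first integrals. Section \ref{s3} proves the linear estimate, and Section \ref{s4} turns it into an estimate for $\kappa$. Section \ref{s5} proves the two theorems. There we follow the scheme of \cite{SUV16,Bohr}, in which a local estimate is iterated layer by layer with the help of interpolation. As in \cite{Bohr}, we keep the depth of the layers uniform on $C^k$-balls. Section \ref{s6} proves optimality.

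In Sections \ref{s3}--\ref{s5}, orders of differentiability depend only on $\mu$, and the constants in $\lesssim$ and $O(\cdot)$ depend only on $\mu$ and $A$. We may always assume that $\delta$ is small. `Interpolation' refers to inequalities such as $\|f\|_{C^1}\lesssim\|f\|_{C^0}^{1/2}\|f\|_{C^2}^{1/2}$ on sets of fixed size and shape.

\section{Holomorphic First Integrals}\label{s2}

In this section $g$ is a smooth metric on $\R^2$ that equals the Euclidean metric $g_e$ at the origin, and $\epsilon=\|g-g_e\|_{C^k(\R^2)}$ is small. We write $B_r$ for the open Euclidean disc of radius $r$ about $0$, and $B=\bar B_1$.

Let $z(\theta,q)$ be the parallel transport of $e^{i\theta}$ along $t\mapsto\exp_0(tie^{i\theta})$ up to time $q$, and consider the map
\[
(\theta,q,\tau)\mapsto\varphi_\tau(z(\theta,q)).
\]
For $g_e$ it is given by $x=(\tau+iq)e^{i\theta}$, $\vartheta=\theta$. In general it is $O(\epsilon)$-close to this in $C^{k-1}$ on $\{q^2+\tau^2\le4\}$, so $(\theta,q,\tau)$ are coordinates on $SB$. In these coordinates the reversal $v\mapsto-v$ is $(\theta,q,\tau)\mapsto(\theta+\pi,-q,-\tau)$, and
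\begin{equation}\label{coords}
X=\partial_\tau,\qquad \alpha=\dd\tau-J(\theta,q)\,\dd\theta .
\end{equation}
Here $J$ is the scalar Jacobi field with $J=0$ and $\partial_qJ=1$ at $q=0$. The fibre over $0$ is $\{q=\tau=0\}$, and there $\theta=\vartheta$ and $\partial_q=X_\perp$. First integrals on $SB$ are functions of $(\theta,q)$.

\begin{theorem}\label{integrals}
For every $m\ge2$ there are $k,\epsilon_0,C$ such that the following holds on $SB$ if $\epsilon\le\epsilon_0$.
\begin{enumerate}[label=(\roman*)]
\item There is an odd holomorphic first integral $\zeta$ with $\|\zeta-e^{i\vartheta}\|_{C^m}\le C\epsilon$.
\item Let $a_0,a_1,a_2\in C^\infty(S^1)$, where $a_j=\sum_n a_{n,j}e^{in\theta}$ has only the modes $n=j,j+2,\dots$. Then there is an even holomorphic first integral
\[
F=a_0(\theta)+q\,a_1(\theta)+q^2a_2(\theta)+R
\]
with $R=\partial_qR=0$ at $q=0$ and $\|R\|_{C^m}\le C\epsilon\,\sup_{n,j}|a_{n,j}|$.
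\end{enumerate}
\end{theorem}

The bound on $R$ involves no derivatives of the $a_j$. This will allow us to use functions $a_j$ that are sharply peaked near one direction.

The proof rests on two lemmas. The first is a uniform version of the holomorphic integrating factors of \cite{SaU}. It uses the smoothing operator of \cite{PU04}, whose smallness near constant curvature was exploited in \cite{Kr}. Related perturbative first integrals appear in \cite{BMP}. In both lemmas $m$ is given, $k$ is large and $\epsilon$ is small.

\begin{lemma}\label{intfac}
There is a linear map $f\mapsto w$ from $C^{m+1}(B)$ to the odd holomorphic functions on $SB$, with $Xw=f$ and $\|w\|_{C^m}\lesssim\|f\|_{C^{m+1}}$.
\end{lemma}

\begin{proof}
For $h\in C_c^{m+1}(B_2)$ let $u=\int_0^5h\circ\pi\circ\varphi_t\,\dd t$, so that $Xu=-h$ over $\bar B_2$. Put $w=u_1+u_3+\cdots$. Such projections are bounded from $C^{m+1}$ to $C^m$. By \eqref{eta},
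\[
Xw=(\eta_-u)_0=-\tfrac12h+Kh,\qquad Kh=\tfrac i2(X_\perp u)_0 .
\]
Let $y_1,y_2$ be the scalar Jacobi fields along $\pi\circ\varphi_t$ with initial data $(1,0)$ and $(0,1)$. Then $X_\perp(h\circ\pi\circ\varphi_t)=(y_1/y_2)\,\partial_\vartheta(h\circ\pi\circ\varphi_t)$ for $0<t\le5$. Integrating by parts in $\vartheta$, we get
\[
Kh=\frac1{4\pi i}\int_0^5\!\!\int_{S^1}\partial_\vartheta\Big(\frac{y_1}{y_2}-\frac1t\Big)\,h\circ\pi\circ\varphi_t\,\dd\vartheta\,\dd t .
\]
The bracket equals $(ty_1-y_2)/(ty_2)$. It is smooth up to $t=0$ and is $O(\epsilon)$ in $C^{m+2}$. Hence $\|Kh\|_{C^{m+1}(\bar B_2)}\lesssim\epsilon\|h\|_{C^{m+1}}$.

Extend $f$ to $\bar B_2$ by a bounded linear operator, and fix $\chi_0\in C_c^\infty(B_2)$ equal to $1$ on $B$. Solve $-\frac12h_0+K(\chi_0h_0)=f$ by a Neumann series, and take $h=\chi_0h_0$.
\end{proof}

\begin{lemma}\label{smoothing}
For $0\le j\le2$ and $n\ge j$, the first integral $F_{n,j}=q^je^{in\theta}$ satisfies $\|(F_{n,j})_-\|_{C^m(SB)}\lesssim\epsilon(1+n)^{-2}$.
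\end{lemma}

\begin{proof}
Regard $\theta$ and $q$ as functions of $(x,\vartheta)$. For $0\le t\le1$ put $\theta^t=\vartheta+t(\theta-\vartheta)$ and $q^t=(1-t)\im(xe^{-i\vartheta})+tq$. For $l\ge1$ let
\[
c_l^t(x)=\frac1{2\pi}\int_{S^1}(q^t)^je^{i(n\theta^t+l\vartheta)}\,\dd\vartheta .
\]
Then $(F_{n,j})_-=\sum_lc_l^1e^{-il\vartheta}$, and $c_l^0=0$ because $n\ge j$.

For $|\beta|\le m$, the function $\partial_t\partial_x^\beta c^t_l$ is an integral with the same phase, whose amplitude is $O(\epsilon(1+n)^{m+1})$ in $C^{2m+4}$. The phase is $n+l$ times a function whose $\vartheta$-derivative is $\ge\frac12$ and has bounded derivatives. After $2m+4$ integrations by parts we find $\|c_l^1\|_{C^m}\lesssim\epsilon(n+l)^{-m-3}$. Multiply by $l^m$ and sum over $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integrals}]
Let $H$ be an odd first integral. Then $XH_-=-X(H-H_-)$ has only the mode $0$. If $w$ solves $Xw=XH_-$ as in Lemma \ref{intfac}, then $H-H_-+w$ is an odd holomorphic first integral. The choice $H=e^{i\theta}$ proves (i).

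We use (i) with $m+6$ in place of $m$. The function $e^{-i\vartheta}\zeta$ is holomorphic and close to $1$, so its reciprocal is holomorphic. Thus division by $\zeta$ takes odd holomorphic functions to even holomorphic ones. Apply the construction above to $H=\zeta F$, where $F$ is a smooth even first integral, and divide by $\zeta$. Since $H_-=(\zeta F_-)_-$, we obtain a linear map $\mathcal S$ such that $F+\mathcal SF$ is an even holomorphic first integral and
\begin{equation}\label{Sbound}
\|\mathcal SF\|_{C^{m+3}}\lesssim\|F_-\|_{C^{m+6}} .
\end{equation}

It remains to correct the $1$-jet at $q=0$. Let $\Lambda=\{(n,j):0\le j\le2,\ n=j,j+2,\dots\}$, and let $\Lambda'\subset\Lambda$ be the part with $j\le1$. For a first integral $F$, let $(\mathcal JF)_{n,j}$ be the $n$th Fourier coefficient of $\partial_q^jF|_{q=0}$, where $j=0,1$. If $F$ is even and holomorphic, then $\mathcal JF$ is supported in $\Lambda'$, because $X_\perp F=2i\eta_+F$ has only positive modes. For $(n,j)\in\Lambda$, the sequence $\mathcal JF_{n,j}$ is the corresponding unit vector if $j\le1$, and is zero if $j=2$. Hence $\mathcal J\mathcal SF_{n,j}$ is supported in $\Lambda'$ as well.

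By \eqref{Sbound} and Lemma \ref{smoothing}, the operator
\[
\mathcal T:\ell^\infty(\Lambda)\to C^{m+3}(SB),\qquad \mathcal T\mathbf a=\sum a_{n,j}\,\mathcal SF_{n,j},
\]
has norm $O(\epsilon)$. The equation $\mathbf b=-\mathcal J\mathcal T(\mathbf a+\mathbf b)$ therefore has a unique solution in $\ell^\infty(\Lambda')$, and the equation itself shows that $|b_{n,j}|\lesssim\epsilon(1+n)^{-m-2}\|\mathbf a\|_\infty$. Put
\[
R=\sum b_{n,j}F_{n,j}+\mathcal T(\mathbf a+\mathbf b).
\]
Then $\mathcal JR=0$ and $\|R\|_{C^m}\lesssim\epsilon\|\mathbf a\|_\infty$. Moreover $F=\sum(a_{n,j}+b_{n,j})(F_{n,j}+\mathcal SF_{n,j})$ is an even holomorphic first integral.
\end{proof}

\section{Local Stability of Fibrewise Holomorphy}\label{s3}

This section shows that approximate holomorphy of a first integral propagates across a strictly convex curve.

\begin{definition}
Let $U$ be the Euclidean disc of radius $A^{-1}$ about $x_0$. A smooth metric $g$ and a smooth function $\rho$ on $U$ are \emph{$(k,A)$-admissible at $x_0$} if
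\[
\|g\|_{C^k},\ \|g^{-1}\|_{C^0},\ \|\rho\|_{C^k}\le A,\qquad \Hess_g\rho\ge A^{-1}g,\qquad |\dd\rho(x_0)|\ge A^{-1}.
\]
We write $\Gamma=\{\rho=0\}$.
\end{definition}

\begin{theorem}\label{linear}
For every $\mu>0$ there is $k$, and for every $A$ there are $h_0,C>0$, such that the following holds. Let $(g,\rho)$ be $(k,A)$-admissible at $x_0$ with $-h_0\le\rho(x_0)\le0$. Let $W$ be an even function with $\|W\|_{C^k(SU)}\le A$, and suppose that for some $\delta\le\frac12$,
\[
|XW|\le\delta\ \text{ on }SU,\qquad \|W_-(a,\cdot)\|_{L^2}\le\delta\ \text{ for }a\in\Gamma .
\]
Then $\|W_-(x_0,\cdot)\|_{L^2}\le C|\log\delta|^{-\mu}$.
\end{theorem}

\begin{proof}
Fix an integer $N\ge2\mu$ and let $m=N+2$. We first build the three factors of the kernel and then evaluate its flux through $\Gamma$ in two ways.

\textbf{Step (1): Normalisation.} Make an affine change of coordinates and multiply $g$ by a constant, so that $x_0=0$, $g(0)=g_e$, and $B_2$ corresponds to a small neighbourhood of $x_0$. If its size is small in terms of $\mu$ and $A$, then after a cut-off outside $B$ we are in the setting of Section \ref{s2}, with $\epsilon$ as small as we need. We call this \emph{normalising at $x_0$}. It multiplies $X$ by a constant and rotates each fibre, so the hypotheses persist up to constants. After a rotation,
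\[
\rho(0)=-h,\qquad \dd\rho(0)=-b\,\dd(\im x),\qquad 1\lesssim b\lesssim1 .
\]
The distance from $0$ to $\Gamma$ is comparable to $h$. If $h\le\delta^{1/4}$, the conclusion follows from the Lipschitz continuity of $W$, so assume $h>\delta^{1/4}$.

Replace $W(\theta,q,\tau)$ by $W(\theta,q,0)$. This changes $W$ by $O(\delta)$ over $B_{1/2}$, and not at all over $0$. Now $W$ is an exact even first integral, and interpolation gives
\begin{equation}\label{Wsmall}
\|W_-(a,\cdot)\|_{C^1}\lesssim\delta^{1/2},\qquad a\in\Gamma\cap B_{1/2}.
\end{equation}

\textbf{Step (2): The cut-off.} We regard $\rho$ as a function on $SB$. At $\tau=0$ we have $\rho=-h-bq\cos\theta+O(q^2)$ and $\partial_\tau\rho=-b\sin\theta+O(q)$. Moreover $\partial_\tau^2\rho\gtrsim1$ everywhere. Hence, for some $c_1,C_1>0$,
\begin{equation}\label{rho}
\rho\ge-h-b(q\cos\theta+\tau\sin\theta)+c_1\tau^2-C_1q^2 .
\end{equation}
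Fix $r<\frac18$ with $4C_1r\le b/4$, and $\chi\in C_c^\infty(B_{2r})$ equal to $1$ near $\bar B_r$. The geodesic $(\theta,q)$ meets $B_{3r}\cap\{\rho<0\}$ in an interval. Let $\cin(\theta,q)$ and $\cout(\theta,q)$ be the values of $\chi$ at its initial and final point, both zero if it is empty. Put $D=\cin-\cout$, and note that $D(\theta+\pi,-q)=-D(\theta,q)$. We claim that for all sufficiently small $\theta_0,q_0,h_0$:
\begin{enumerate}[label=(\alph*)]
\item $D(\theta,q)=0$ if $|\theta|\le2\theta_0$ and $q\le q_0$;
\item $D$ is bounded in $C^m$ on $\{|q|\le q_0\}$;
\item at $q=0$ we have $\cin=1$ if $\sin\theta\ge0$, and $\cout=1$ if $\sin\theta\le0$.
\end{enumerate}

For (a), we have $|q|,|\tau|\le4r$ and $q^2+\tau^2\ge r^2/2$ over $\bar B_{3r}\setminus B_r$. There \eqref{rho} gives
\[
\rho\ge c_1\tau^2+\tfrac14b|q|-h-8br\theta_0-2bq_0>0 .
\]
So the interval is empty or lies in $B_r$.

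For (b), write $D=-\int_{\rho<0}\partial_\tau\chi\,\dd\tau$. On the support of the integrand, $|\tau|\ge r/2$. At a zero of $\rho$ in this support, convexity gives $\tau\partial_\tau\rho\ge c\tau^2-\rho(\theta,q,0)\gtrsim1$. Now (b) follows from the implicit function theorem.

For (c), suppose that $q=0$ and $\tau\sin\theta\le0$. Then $\rho\ge-h+c_1\tau^2$ by \eqref{rho}, so this half of the geodesic reaches $\Gamma$ inside $B_r$.

\textbf{Step (3): The phase.} Fix $\theta_0$. Choose a smooth $p\ge0$ on $S^1$, supported in $|\theta|\le\theta_0$, with $\int p=1$. Put $p_n=\int pe^{-in\theta}\dd\theta$ and
\[
a_1=-\sum_{n=1,3,\dots}p_ne^{in\theta},\qquad a_2=\sum_{n=2,4,\dots}p_ne^{in\theta}.
\]
Let $\Psi=qa_1+q^2a_2+R$ be the holomorphic first integral from Theorem \ref{integrals}. Since $|p_n|\le1$, the choice of $\epsilon$ in Step (1) can be made to ensure $|R|\le q^2/4$ for $|q|\le\frac12$, \emph{independently of $\theta_0$}. Summing the Fourier series, we get
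\[
\re\Psi=-\frac{q^2}2-\frac\pi2p(\theta)(q-q^2)-\frac\pi2p(\theta-\pi)(-q-q^2)+\re R .
\]
By (a), the two middle terms are non-positive wherever $D\ne0$. Hence
\begin{equation}\label{damping}
\re\Psi\le-q^2/4\quad\text{if }D(\theta,q)\ne0\text{ or }|\sin\theta|\ge\sin2\theta_0 .
\end{equation}
Away from $0$ and $\pi$ we have $\sum_{n=1,3,\dots}e^{in\theta}=i/(2\sin\theta)$ as distributions. So for $|\sin\theta|\ge\sin2\theta_0$,
\begin{equation}\label{sign}
\partial_q\Psi(\theta,0)=i\beta(\theta),\qquad \beta(\theta)=-\frac12\int\frac{p(\theta')\,\dd\theta'}{\sin(\theta-\theta')} .
\end{equation}
In particular $|\beta|\ge\frac12$ and $\sgn\beta=-\sgn\sin\theta$. We decrease $q_0$ so that $|\partial_q\Psi|\ge\frac14$ for these $\theta$ and $|q|\le q_0$.

\textbf{Step (4): The pole.} Theorem \ref{integrals}, with $a_1=e^{i\theta}$ and $a_0=a_2=0$, gives an even holomorphic first integral
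\begin{equation}\label{sigma}
\sigma=qe^{i\theta}E,\qquad E(\theta,0)=1,\qquad \|E-1\|_{C^{m-1}}\le C_m\epsilon .
\end{equation}
Let $0\ne a\in B_{3r}$. The functions $q$ and $\tau$ vanish over $0$ and are $\epsilon$-close to their Euclidean versions. Hence on the fibre over $a$,
\begin{equation}\label{qfibre}
\tau+iq=ae^{-i\vartheta}+|a|\,f,\qquad \|f\|_{C^m(S^1)}\le C_m\epsilon .
\end{equation}
Thus $q$ has exactly two zeros $\vartheta_0$ and $\vartheta_0+\pi$ on this fibre. They are simple, and at each of them $\partial_\vartheta q$ has the sign of $-\tau$.

Write $\sigma=(e^{2i\vartheta}-e^{2i\vartheta_0})H$. By \eqref{sigma} and \eqref{qfibre}, $H/|a|$ is $C^1$-close to a constant of modulus $\frac12$. Its Fourier coefficients satisfy $|H_{n-2}|=|H_n|$ for $n<0$, so they vanish for $n<0$. Hence $H$ and $1/H$ are holomorphic, and the distribution
\[
\sigma^{-1}:=H^{-1}\lim_{t\downarrow0}\big(e^{2i(\vartheta+it)}-e^{2i\vartheta_0}\big)^{-1}
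\]
has no negative modes. Its norm as a functional on $C^1(S^1)$ is $O(|a|^{-1})$.

Near a zero of $q$ this distribution equals $(e^{i\theta}E)^{-1}(q\pm i0)^{-1}$, where the sign is that of $\partial_\vartheta q$. Suppose that $a\in\Gamma$. Since $\rho(0)<0$, the geodesics through $0$ cross $\Gamma$ transversally. They enter $\{\rho<0\}$ when $\tau<0$ and leave it when $\tau>0$. So the sign is $+$ at an entry and $-$ at an exit.

\textbf{Step (5): The flux.} For even $n\ge0$ let $F_n$ be given by Theorem \ref{integrals} with $a_0=e^{in\theta}$ and $a_1=a_2=0$. Then $\|F_n\|_{C^m}\lesssim(1+n)^m$. Take $\zeta$ from part (i), of class $C^{m+2}$. Let $\nu$ be the unit normal of $\Gamma$ that points into $\{\rho<0\}$, and let $\dd a$ be arc length. For $\lambda\ge1$ define
\[
I=\int_\Gamma\chi(a)\int_{S^1}W\,\zeta^3F_n\,e^{\lambda\Psi}\,\sigma^{-1}\langle v,\nu\rangle\,\dd\vartheta\,\dd a .
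\]
By \eqref{flux}, we may replace $W$ by $W_-$ in this integral. Since $|a|\gtrsim h>\delta^{1/4}$ on $\Gamma$, \eqref{Wsmall} gives
\begin{equation}\label{first}
|I|\lesssim(1+n)^m\delta^{1/4}e^{C_2\lambda}
\end{equation}
for some constant $C_2$.

On the other hand, $|\langle v,\nu\rangle|\dd\vartheta\,\dd a=|\dd\alpha|=\partial_qJ\,\dd\theta\,\dd q$ on $SB|_\Gamma$, and $\langle v,\nu\rangle$ is positive at entries and negative at exits. Put $\Phi=W\zeta^3F_n\,\partial_qJ/(e^{i\theta}E)$, which is a function of $(\theta,q)$. By Step (4),
\begin{align*}
I&=\iint\Phi\,e^{\lambda\Psi}\Big(\frac{\cin}{q+i0}-\frac{\cout}{q-i0}\Big)\dd\theta\,\dd q\\
&=\mathrm{p.v.}\!\iint D\,\Phi\,e^{\lambda\Psi}\,\frac{\dd q}{q}\,\dd\theta-i\pi\int\big((\cin+\cout)\Phi\big)(\theta,0)\,\dd\theta .
\end{align*}
Split the principal value with a smooth cut-off in $q$. By \eqref{damping}, the part in $|q|\ge q_0/2$ is exponentially small in $\lambda$. By (a), the part in $|q|<q_0$ involves only $|\sin\theta|\ge\sin2\theta_0$. There Lemma \ref{pv} applies, in view of (b), \eqref{damping} and \eqref{sign}. We obtain
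\[
I=-i\pi\int\big((\cin+\cout+D\sgn\sin\theta)\,\Phi\big)(\theta,0)\,\dd\theta+O\big((1+n)^m\lambda^{-N}\big).
\]
By (c), the factor in front of $\Phi$ equals $2$. Moreover $\Phi(\theta,0)=WZe^{i(n+2)\theta}$, where $W$ and $Z=(e^{-i\vartheta}\zeta)^3$ are restricted to the fibre over $0$. Compare with \eqref{first} and choose $\lambda=|\log\delta|/(8C_2)$. This gives
\[
|(WZ)_{-n-2}|\lesssim(1+n)^m|\log\delta|^{-N},\qquad n=0,2,4,\dots
\]
The same coefficients are $O((1+n)^{-m-2})$ by smoothness, and the odd modes of $WZ$ vanish. Taking the geometric mean of the two bounds, we get $\|(WZ)_-\|_{L^2}\lesssim|\log\delta|^{-N/2}$. Finally $W_-=(Z^{-1}(WZ)_-)_-$, because $Z^{-1}$ is holomorphic.
\end{proof}

\section{Local Stability of Approximate Conjugacies}\label{s4}

Let $g_1$ be a metric on $U$, and let $g_2$ be a smooth metric on $\R^2$ with $\|g_2\|_{C^k},\|g_2^{-1}\|_{C^0}\le A$. An index $1$ or $2$ indicates the metric to which an object belongs.

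\begin{definition}
A smooth map $\kappa:S_1U\to S_2\R^2$ is a \emph{$\delta$-conjugacy} if its derivatives of orders $1,\dots,k$ are bounded by $A$ and, for all $z\in S_1U$,
\begin{equation}\label{conj}
|\dd\kappa(X_1)-X_2\circ\kappa|\le\delta,\quad |\kappa^*\alpha_2-\alpha_1|\le\delta,\quad \operatorname{dist}(\kappa(-z),-\kappa(z))\le\delta .
\end{equation}
Here $-z$ is the reversed vector. We measure how far $\kappa$ is from preserving fibres by
\[
Y(x)=\frac1{2\pi}\int_{S^1}\pi\kappa(x,\vartheta)\,\dd\vartheta,\qquad \osc(x)=\max_\vartheta|\pi\kappa(x,\vartheta)-Y(x)| .
\]
\end{definition}

\begin{theorem}\label{nonlinear}
For every $\mu>0$ there is $k$, and for every $A$ there are $h_0,C>0$, such that the following holds. Let $(g_1,\rho)$ be $(k,A)$-admissible at $x_0$ with $\rho(x_0)\ge-h_0$. Let $\kappa$ be a $\delta$-conjugacy with $\delta\le\frac12$, and suppose that $\osc\le\delta$ on $\{\rho\ge0\}$. Then $\osc(x_0)\le C|\log\delta|^{-\mu}$.
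\end{theorem}

We first relate $\osc$ to the metrics.

\begin{lemma}\label{isometry}
If $\osc\le\epsilon$ on a closed disc of fixed radius and $\delta\le\epsilon\le1$, then on that disc
\[
\kappa(x,v)=(Y(x),\dd Y_xv)+O(\epsilon^{1/2}),\qquad Y^*g_2=g_1+O(\epsilon^{1/2}).
\]
\end{lemma}

\begin{proof}
By interpolation, $\pi\kappa-Y\circ\pi$ is $O(\epsilon^{1/2})$ in $C^1$. Applying $X_1$ and using \eqref{conj} gives the first formula. The second follows because $\kappa(x,v)$ is a unit vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonlinear}]
We may assume $\rho(x_0)<0$. Each $a\in\Gamma$ near $x_0$ lies in a closed disc of fixed radius inside $\{\rho\ge0\}$. By Lemma \ref{isometry} and interpolation, $\kappa(a,\cdot)$ is $O(\delta^{1/4})$-close in $C^1$ to a linear isometry $L_a:(T_a,g_1)\to(T_{Y(a)},g_2)$. There is such a point $a$ within $O(h_0)$ of $x_0$.

Normalise $g_2$ at $Y(x_0)$, and write $\kappa(x_0,\vartheta)=(\theta,q,\tau)(\vartheta)$ in the coordinates of Section \ref{s2} for $g_2$. After rotating or reflecting these coordinates we have
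\begin{equation}\label{close}
\|\theta-\vartheta\|_{C^1}+\|q\|_{C^0}+\|\tau\|_{C^0}\lesssim\eta:=h_0+\delta^{1/4}.
\end{equation}
There is a disc $U'$ of fixed radius about $x_0$ such that, for small $\eta$, the map $\pi\kappa$ sends $S_1U'$ into $B_{1/2}$, and $L_a$ preserves orientation for all $a\in\Gamma\cap U'$.

Let $\sigma$ be the first integral \eqref{sigma} of $g_2$, with as many derivatives as Theorem \ref{linear} requires for the exponent $2\mu$. Let $W$ be the even part of $\sigma\circ\kappa$. Then $X_1W=O(\delta)$. Moreover $W_-=O(\delta^{1/4})$ on the fibres over $\Gamma$, because $\sigma\circ L_a$ is even and holomorphic. For small $h_0$, Theorem \ref{linear} on $U'$ gives
\begin{equation}\label{omega}
\|W_-(x_0,\cdot)\|_{L^2}\lesssim\omega:=|\log\delta|^{-2\mu}.
\end{equation}

We show that $\mathcal E=\|q\|_{L^2}+\|\tau\|_{L^2}$ is $O(\omega)$. Write $\hat q(n)$ and $\hat\tau(n)$ for the Fourier coefficients in $\vartheta$. By the last condition in \eqref{conj}, $q$ and $\tau$ are odd up to $O(\delta)$. By \eqref{sigma} and \eqref{close},
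\[
\sigma\circ\kappa(x_0,\vartheta)=qe^{i\vartheta}+O(\eta|q|).
\]
So \eqref{omega} controls the odd modes $n\le-3$ of $q$. As $q$ is real,
\begin{equation}\label{high}
\Big(\sum_{n\ne\pm1}|\hat q(n)|^2\Big)^{1/2}\lesssim\omega+\eta\mathcal E .
\end{equation}

Next, $\alpha_1$ vanishes on fibres. By \eqref{coords} and the second condition in \eqref{conj},
\[
\tau'=J(\theta,q)\,\theta'+O(\delta)=q+O(\eta|q|+\delta).
\]
Since $\hat\tau(0)=O(\delta)$, this gives
\begin{equation}\label{tau}
\|\tau\|_{L^2}\lesssim\|q\|_{L^2}+\delta,\qquad \hat\tau(-1)=i\hat q(-1)+O(\eta\mathcal E+\delta).
\end{equation}

Finally, $\pi\kappa(x_0,\cdot)=(\tau+iq)e^{i\theta}+O(\tau^2+q^2)$ has mean zero, by the definition of $Y$. Hence $\hat\tau(-1)+i\hat q(-1)=O(\eta\mathcal E)$, and \eqref{tau} yields $|\hat q(\pm1)|\lesssim\eta\mathcal E+\delta$. Together with \eqref{high} and \eqref{tau}, this shows $\mathcal E\lesssim\omega+\eta\mathcal E$. For small $\eta$ we get $\mathcal E\lesssim\omega$, and interpolation gives $\osc(x_0)\lesssim\omega^{1/2}$.
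\end{proof}

\section{Proof of the Stability Estimates}\label{s5}

We now construct approximate conjugacies from the data. Throughout, $\delta'$ stands for $C\delta^\gamma$, where $\gamma>0$ depends only on $\mu$ and may decrease from line to line. This is harmless, since $|\log\delta'|$ is comparable to $|\log\delta|$.

\subsection{Extension across the boundary}
The next lemma is a local form of the boundary determination results in \cite{LSU,SU}. We include the short proof.

\begin{lemma}\label{jets}
Let $m$ be given and let $k$ be large. Under the hypotheses of Theorem \ref{local}, $G_1$ and $G_2$ extend smoothly to a square of fixed size about the origin. The extensions are bounded in $C^m$, and $\|G_1-G_2\|_{C^m(\{s\le0\})}\le\delta'$.
\end{lemma}

\begin{proof}
Put $f=G_1-G_2$. We show by induction on $j\le m$ that $|\partial_s^jf(t,0)|\le\delta'$, shrinking the interval slightly at each step. Let $\eta\ge\delta$ bound the derivatives of lower order, and put $b=\partial_s^jf(t_0,0)$. By symmetry we may assume $b\ge0$.

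For small $l$, the shortest $g_1$-path from $(t_0,0)$ to $(t_0+l,0)$ is a graph $s=s(t)$ with $s''=G_1\partial_sG_1+O(s')$. Hence $s'=O(l)$ and $-s''$ is comparable to $1$. It follows that $0\le s\lesssim l^2$ and $\int s^j\dd t\gtrsim l^{2j+1}$. Along the path,
\[
f\ge bs^j/j!-C(\eta+l^{2j+1}).
\]
Its $g_1$-length minus its $g_2$-length is at most $d_{g_1}-d_{g_2}\le\delta$. This difference is the integral of $f$ against a weight with values in $[\frac12,1]$. Therefore $b\lesssim\eta l^{-2j-1}+l$, and the choice $l=\eta^{1/(2j+2)}$ completes the induction.

Write $f=P+f_1$, where $P$ is the Taylor polynomial in $s$ of degree $m$. By interpolation in $t$, $\|P\|_{C^m}\le\delta'$. Extend $G_1$ and $f_1$ to $s<0$ by Seeley's operator \cite{Se}, which is bounded in every $C^j$-norm, and cut $f_1$ off smoothly between $s=-\delta$ and $s=-2\delta$. As $f_1$ vanishes to order $m+1$ at $s=0$, the result is $O(\delta)$ in $C^m(\{s\le0\})$. Define $G_2=G_1-P-f_1$ there.
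\end{proof}

By a further cut-off, we regard both extensions as metrics on $\R^2$ that are bounded in $C^m$ and have bounded inverses. We take $m$ so large that the maps $\kappa$ below have the regularity that Theorem \ref{nonlinear} requires for the exponent $2\mu$. Both circle bundles are identified with $\R^2\times S^1$. Over $\{s\le0\}$, the differences $X_1-X_2$ and $\alpha_1-\alpha_2$ are $O(\delta')$. By Gronwall's inequality, for bounded $t$,
\begin{equation}\label{gronwall}
\varphi^2_t(z)=\varphi^1_t(z)+O(\delta')\quad\text{as long as the $g_1$-geodesic stays in }\{s\le0\}.
\end{equation}

\subsection{Proof of Theorem \ref{local}}
Near the origin, $\rho=-s+s^2$ is strictly convex for both metrics, $\{\rho\ge0\}=\{s\le0\}$, and $\dd s(v)=\sin\vartheta$. Fix a small $T>0$. By convexity there is $r>0$ such that $\varphi^1_{-T}(x,\vartheta)$ lies over $\{s\le-cT^2\}$ whenever $|x|\le r$ and $\sin\vartheta\ge-r$. Over $B_r$ define
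\[
\kappa_-=\varphi_T^2\circ\varphi^1_{-T}\ \text{ for }\sin\vartheta\ge-r,\qquad \kappa_+=\varphi_{-T}^2\circ\varphi^1_{T}\ \text{ for }\sin\vartheta\le r .
\]
Each flow preserves its own generator and contact form. So both maps satisfy the first two conditions in \eqref{conj}, with $\delta'$ in place of $\delta$. Also $\kappa_+(-z)=-\kappa_-(z)$.

We claim that $\kappa_+=\kappa_-+O(\delta')$ where $|\sin\vartheta|\le r$. Let $\tilde d_i$ be the distance function of the extension of $g_i$. A shortest path between two points of $\{s<0\}$ near the origin meets $\{s\ge0\}$ in at most one chord. Replacing that chord by a shortest path of the other metric shows that $|\tilde d_1-\tilde d_2|\le\delta'$ for such points.

Now let $z^\pm=\varphi^1_{\pm T}(z)$. On a neighbourhood of $(\pi z^-,\pi z^+)$ of fixed size, both $\tilde d_i$ are bounded in $C^2$. By interpolation, their gradients agree up to $\delta'$. Thus the short $g_2$-geodesic from $\pi z^-$ to $\pi z^+$ has initial vector $z^-+O(\delta')$, final vector $z^++O(\delta')$ and length $2T+O(\delta')$. This proves the claim, and by interpolation it also holds in $C^1$.

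Glue $\kappa_\pm$ with a partition of unity in $\vartheta$. The result is a $\delta'$-conjugacy $\kappa$ over $B_r$. If $z$ lies over $\{s\le0\}$, then by convexity one of its two half-geodesics stays there for time $T$. So $\kappa(z)=z+O(\delta')$ by \eqref{gronwall}, and $\osc\le\delta'$ on $\{\rho\ge0\}$. Theorem \ref{nonlinear} now gives
\[
\osc\lesssim\omega:=|\log\delta|^{-2\mu}
\]
on a disc of fixed radius about the origin.

The lines $t=\mathrm{const}$ are unit speed geodesics of both metrics, so $\kappa(x,\partial_s)=(x,\partial_s)$. Hence $|Y(x)-x|\le\osc(x)$, and interpolation gives $\dd Y=\mathrm{id}+O(\omega^{1/2})$. By Lemma \ref{isometry}, $g_2=g_1+O(\omega^{1/2})$ on this disc. \qed

\subsection{Layer stripping and proof of Theorem \ref{global}}
Let $t$ be the polar angle, $s=1-|x|$ and $M_r=\{s\ge-r\}$.

\textbf{Step (1): Gauge and extension.} We may assume that $g_i=\dd s^2+G_i^2\dd t^2$ in a collar of fixed width. To arrange this, pull $g_i$ back by a diffeomorphism that interpolates between its normal exponential map and the identity. If the cut-off $\chi(s)$ is supported near $s=0$ and $s\chi'(s)$ is small, this map and its inverse obey bounds that depend only on $A$, with a fixed loss of derivatives.

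Shortest paths between boundary points are geodesics. So the hypothesis on the lens data implies that the boundary distances agree up to $O(\delta)$. The construction of Lemma \ref{jets}, carried out along the whole circle, then extends both metrics to $\R^2$ so that they are $\delta'$-close on $M_{2r}\setminus M$. We choose the fixed number $r$ so small that the circles $\{s=\mathrm{const}\}$ in this annulus are strictly convex for $g_1$, and that $\rho$ extends to a strictly convex function on $M_{2r}$.

\textbf{Step (2): The conjugacy.} For $z$ over $M_r$, let $T_-(z)$ and $T_+(z)$ be the backward and forward exit times from $M_{2r}$ for $g_1$. They are bounded because $\rho$ is strictly convex, and their derivatives are bounded because the exit is uniformly transversal. Put
\[
z^\pm=\varphi^1_{\pm T_\pm(z)}(z),\qquad \kappa_\pm(z)=\varphi^2_{\mp T_\pm(z)}(z^\pm).
\]
Both maps intertwine the flows, and $\kappa_+(-z)=-\kappa_-(z)$. Moreover $\kappa_-^*\alpha_2-\alpha_1$ is the pull-back of $\alpha_2-\alpha_1$ under $z\mapsto z^-$, so it is $O(\delta')$.

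The $g_1$-geodesic from $z^-$ to $z^+$ meets $M$ in at most one chord. Using the lens data on this chord and \eqref{gronwall} on the rest, we get $\kappa_+=\kappa_-+O(\delta')$. Hence $\kappa=\kappa_-$ is a $\delta'$-conjugacy. Over the annulus $\mathcal A=\{-r\le s\le0\}$, one of the two half-geodesics avoids the interior of $M$. So
\begin{equation}\label{outside}
\kappa=\mathrm{id}+O(\delta')\quad\text{over }\mathcal A .
\end{equation}

\textbf{Step (3): The last layer.} There is $r_1>0$ such that, for $x_0\in M$ and $\delta'\le\epsilon\le\frac12$,
\begin{equation}\label{last}
\osc\le\epsilon\ \text{ on }M_r\cap\{|x-x_0|\ge r_1\}\quad\Longrightarrow\quad \osc(x_0)\lesssim|\log\epsilon|^{-2\mu}.
\end{equation}
To see this, apply Theorem \ref{nonlinear} with the function $\re(x-x_0)+C|x-x_0|^2-h_0$. It is strictly convex near $x_0$ for large $C$, and it is negative on a disc of fixed radius $r_1$ about $x_0$.

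\textbf{Step (4): Induction over the layers.} Let $\rho_*$ be the minimum of $\rho$ on $M$, attained at $x_*$. Convexity along a shortest path in $M$ from $x_*$ to $x$ gives
\[
|x-x_*|^2\lesssim\rho(x)-\rho_*\lesssim|\dd\rho(x)|,\qquad x\in M.
\]
Fix $\eta>0$ so that $M\cap\{\rho\le\rho_*+2\eta\}$ has diameter less than $r_1$. At every point of $M\cap\{\rho\ge\rho_*+\eta\}$, and for every $c\in[\rho_*,\max_M\rho]$, the pair $(g_1,\rho-c)$ is admissible with uniform constants. Theorem \ref{nonlinear} therefore applies with a single depth $h_0$, and we may take $h_0\le\eta$.

Put $c_j=\max_M\rho-jh_0$ and $\Omega_j=\mathcal A\cup(M\cap\{\rho\ge c_j\})$. A strictly convex function has no interior maximum, so $\Omega_0=\mathcal A$. By \eqref{outside}, $\osc\le\epsilon_0:=\delta'$ there. If $\osc\le\epsilon_j$ on $\Omega_j$ and $c_j\ge\rho_*+2\eta$, then Theorem \ref{nonlinear}, applied to $\rho-c_j$, gives
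\[
\osc\le\epsilon_{j+1}:=C|\log\epsilon_j|^{-2\mu}\quad\text{on }\Omega_{j+1}.
\]
After a bounded number of steps we have $c_j<\rho_*+2\eta$, and one application of \eqref{last} covers the rest of $M$. Let $N$ be the total number of steps. It is bounded in terms of $\mu$ and $A$, and we may increase it to that bound. For $\delta\le\delta_0$ we conclude that
\[
\osc\lesssim\ell_N(\delta)^{-2\mu}\quad\text{on }M_r .
\]

\textbf{Step (5): The diffeomorphism.} By Lemma \ref{isometry}, $Y^*g_2=g_1+O(\ell_N(\delta)^{-\mu})$ on $M$. By \eqref{outside} and interpolation, $Y-\mathrm{id}$ is $O(\delta')$ in $C^1(\partial M)$. With a fixed cut-off $\chi$ equal to $1$ near $s=0$, put
\[
\psi=Y-\chi(s)\,(Y-\mathrm{id})(t,0).
\]
Then $\psi$ is bounded in $C^2$, fixes $\partial M$, and satisfies the same estimate as $Y$. For small $\delta_0$ it is an immersion of $M$ into $\R^2$. Its Jacobian has constant sign, so by degree theory the points inside $\partial M$ have one preimage and the points outside have none. Since $\psi$ is open, no interior point is mapped to $\partial M$. Thus $\psi$ is a diffeomorphism of $M$. Undoing the changes of gauge from Step (1) finishes the proof. \qed

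\section{Optimality of the Local Estimate}\label{s6}

We show that Theorem \ref{local} is sharp up to the exponent, by Mandache's entropy argument \cite{Ma}. See \cite{KRS} for a general account of this method.

\begin{theorem}\label{sharp}
Let $k\ge2$ and $0<h<\frac12$. There is $c>0$ such that, for every small $\delta$, there are $g_1,g_2\in\G(k,4)$ with
\[
\sup_{[-1/2,1/2]^2}|d_{g_1}-d_{g_2}|\le\delta,\qquad \sup_{[-h,h]\times[0,h]}|G_1-G_2|\ge c\,|\log\delta|^{-7k}.
\]
\end{theorem}

\begin{proof}
Fix a non-zero $b\in C_c^\infty(0,h)$ of Gevrey class $2$. Consider $G=1-s/4+a(t)b(s)$, also for $s<0$, where $a\in C_c^\infty(-h,h)$ ranges over a small $C^k$-ball. For $a=0$ this is the Euclidean metric near a circle of radius $4$. Hence the shortest paths in question, extended as geodesics, are graphs $s(t)$ over $[-1,1]$ that are close to straight lines. Their initial data $(s,s')(-1)$ lie in a fixed compact set $K$, on a neighbourhood of which all the geodesics exist as graphs. Let $P_a:K\to\R^3$ send the initial data to $s(1)$, $s'(1)$ and the length.

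Put $L=|\log\delta|$. We claim that the family $\{P_a\}$ can be covered by $\exp(CL^7)$ sets of diameter $\delta$ in the supremum norm. Extend $b$ with a large period, and truncate its Fourier series at order $n=CL^2$. As the coefficients are $O(e^{-c|j|^{1/2}})$, this changes $P_a$ by at most $\delta/4$. The truncation is bounded, together with its first two derivatives, on $|\im s|\le1/n$. By Gronwall's inequality, the modified map $P_a$ is holomorphic and bounded on a complex $c/n$-neighbourhood of $K$, uniformly in $a$. It is thus determined up to $\delta/4$ by $O(L^2)$ rescaled Taylor coefficients at each of $O(n^2)$ points, each given to $O(L)$ digits. This proves the claim.

Now take sums of $j$ disjointly supported bumps of height $0$ or $cj^{-k}$. This gives $2^j$ admissible functions $a$. For $j$ a large multiple of $L^7$, two of them satisfy $|P_{a_1}-P_{a_2}|\le\delta$, while $\sup|G_1-G_2|\gtrsim L^{-7k}$.

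It remains to compare the distances. Extend the shortest $g_1$-path from $(t,0)$ to $(t',0)$, where $t<t'$, to a geodesic over $[-1,1]$. Outside $[t,t']$ it lies in $\{s\le0\}$, near which the two metrics coincide. The $g_2$-geodesic with the same initial data agrees with it up to $t$. Solving the geodesic equation backwards from $1$ shows that at $t'$ the positions and lengths agree up to $O(\delta)$. So $d_{g_2}(t,t')\le d_{g_1}(t,t')+C\delta$. Exchange the two metrics, and replace $\delta$ by $\delta/C$.
\end{proof}

\section{Appendix}

We record the principal value asymptotics used in Section \ref{s3}.

\begin{lemma}\label{pv}
Let $N\ge1$, $f\in C_c^{N+1}(-q_0,q_0)$ and $\Psi\in C^{N+2}[-q_0,q_0]$. Suppose that $\Psi(0)=0$, $\Psi'(0)=i\beta$ with $\beta\in\R$, $\re\Psi\le0$ and $|\Psi'|\ge\frac14$. Then for $\lambda\ge1$,
\[
\Big|\,\mathrm{p.v.}\!\int fe^{\lambda\Psi}\frac{\dd q}q-i\pi f(0)\sgn\beta\,\Big|\le C\lambda^{-N}\|f\|_{C^{N+1}},
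\]
where $C$ depends only on $N$, $q_0$ and $\|\Psi\|_{C^{N+2}}$.
\end{lemma}

\begin{proof}
The $\lambda$-derivative of the integral is $\int f\,(\Psi/q)\,e^{\lambda\Psi}\dd q$. After $N+1$ integrations by parts, this is $O(\lambda^{-N-1}\|f\|_{C^{N+1}})$. So it suffices to identify the limit as $\lambda\to\infty$. For fixed $T$, the part $|q|\le T/\lambda$ tends to $f(0)\,\mathrm{p.v.}\!\int_{-T}^Te^{i\beta u}\dd u/u$. One integration by parts bounds the rest by $O(1/T)+o(1)$. Now let $T\to\infty$.
\end{proof}

\end{document}
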